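\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{subsection}
\let\ge\geqslant
\let\le\leqslant
\let\la\langle
\let\ra\rangle
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\PP{\mathbb P}
\def\G{\mathbb G}
\def\m{\mathfrak m}
\def\e{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tr}{Tr}

\title{Real conics on real Fano hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every real Fano hypersurface contains a real conic, possibly degenerate, and that each of its real points lies on one. For a hypersurface of degree $n$ in $\PP^n$ we supply the real conics through a general real point with signs and show that their sum is $\frac12(n!-m^2)$, where $m$ is an integer attached to the point. This sum never vanishes, since $n!$ is not a square. The count extends to complete intersections and to all fields of characteristic $0$.
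\end{abstract}

\maketitle

\begin{flushright}\small
Between two truths of the real domain, the easiest and shortest path\\
quite often passes through the complex domain.\\[2pt]
\emph{Paul Painlev\'e}
\end{flushright}

\section{Introduction}
Throughout the paper, a subvariety of a complex projective space is called \emph{real} if it is given by equations with real coefficients. Its real locus, marked by the subscript $\R$, is allowed to be empty. The word \emph{conic} means a non-singular plane conic, unless the contrary is stated. All fields have characteristic $0$.

\subsection{The setting}\label{setting}
Let $X\subset\PP^n$ be defined by forms $F_1,\dots,F_r$ of positive degrees $d_1,\dots,d_r$. We put
$$
d=\sum_j d_j,\qquad \mu=\prod_j d_j!\,.
$$
A non-singular complete intersection is a Fano variety if $d\le n$, and it has \emph{index one} if $d=n$.

Given $p\in X$, choose coordinates $[x_0:x]$, $x=(x_1,\dots,x_n)$, in which $p=[1:0]$, and expand
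$$
F_j(x_0,x)=\sum_{i=1}^{d_j}f_{ji}(x)\,x_0^{d_j-i},\qquad \deg f_{ji}=i.
$$
The $d$ forms $f_{ji}$ are the components of the \emph{Taylor map} $f$ of $X$ at $p$. Its non-trivial zeros are the directions of the lines of $X$ through $p$. Such lines exist if $d<n$, but they need not be real.

If $d=n$ and $p$ is a real point lying on no real line of $X$, then $f:\R^n\to\R^n$ is proper. We denote its topological degree by $\ind(p)$. Up to sign, it does not depend on the choices made (see Subsection \ref{local}).

A point $p$ of a non-singular complete intersection of index one will be called \emph{general} if no complex line of $X$ passes through $p$ and all the complex conics of $X$ through $p$ have trivial normal bundle. These conics are then finite in number. General points are generic in the Zariski sense (see Lemma \ref{general}).

\subsection{Main results}
We begin with an existence statement, in which $X$ may have arbitrary singularities.

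\begin{theorem}\label{main-1}
Let $X\subset\PP^n$ be defined by real forms with $d\le n$.
\begin{enumerate}
\item If $X_\R=\varnothing$, then $X$ contains a real conic.
\item If $d<n$, or if $\mu$ is not a perfect square, then every point of $X_\R$ lies on a real line, on a pair of conjugate lines, or on a real conic contained in $X$.
\end{enumerate}
In particular, both conclusions hold for all hypersurfaces of degree $2\le d\le n$.
\end{theorem}

The main case of part (2) is $d=n$, and it comes from a signed count. In Subsection \ref{kinds} we attach to each real conic $C$ through a general real point an intrinsic sign $s(C)=\pm1$.

\begin{theorem}\label{main-2}
For a general real point $p$ of a non-singular real complete intersection of index one, the real conics through $p$ satisfy
\begin{equation}\label{count}
\sum_{C\ni p}s(C)=\frac{\mu-\ind(p)^2}2 .
\end{equation}
\end{theorem}

For hypersurfaces the correction term often vanishes, and the resulting lower bound is optimal.

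\begin{theorem}\label{main-3}
Let $p$ be a general real point of a non-singular real hypersurface $X\subset\PP^n$ of degree $n\ge2$. Assume that $n\equiv2,3\bmod 4$, or that the component of $X_\R$ containing $p$ lies in an affine chart. Then at least $n!/2$ real conics of $X$ pass through $p$. For each $n$, there are such pairs $(X,p)$ with exactly $n!/2$ real conics.
\end{theorem}

On an arbitrary non-singular real quartic threefold, \eqref{count} shows that at least $4$ of the $972$ conics through a general real point are real. In Section \ref{forms} we prove a version of \eqref{count} over any field, where the right-hand side becomes minus the second exterior power of a quadratic form (Theorem \ref{arithmetic}).

\subsection{The context}
Koll\'ar \cite{K-local} proved that each real point of a non-singular projective rationally connected real variety lies on a real rational curve. He also asked whether such a variety of positive dimension contains a real curve of geometric genus $0$ when it has no real points (see \cite{AK}, \cite{BW}). For Fano hypersurfaces this would follow from Lang's conjecture \cite{Lang} on function fields of real curves without real points, and quartic threefolds were the first test case. Benoist and Wittenberg \cite{BW} found curves of even genus on these threefolds, and left open whether the degree of such curves can be bounded uniformly. Recently Wu \cite{Wu} proved Lang's conjecture for curves over $\R$, which gives a curve of genus $0$ of unspecified degree. Theorem \ref{main-1} gives the least possible degree, and thus also the uniform bound (Corollary \ref{closed}).

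Over $\C$, the number of conics through a general point of a hypersurface of index one is known, see \cite{JNS}. For $n=3$ these conics are residual to the $27$ lines of a cubic surface. The sum \eqref{count} is then $3$, the same as the difference between the numbers of Segre's hyperbolic and elliptic lines \cite{Segre}, \cite{FK}, \cite{OT}. Theorem \ref{arithmetic} gives in this case the form $15\la1\ra+12\la-1\ra$ found for lines by Kass and Wickelgren \cite{KW-cubic}.

Signed counts of real rational curves through real points were introduced by Welschinger, for surfaces and for threefolds \cite{W}. The value $n!/2$ is to be expected from Floer theory, since a real conic consists of two discs and $-n!$ is an eigenvalue of the quantum multiplication by $c_1$ (cf.~\cite{Sheridan}). Formula \eqref{count} holds in every dimension and with no assumption on $X_\R$. In this generality the sum is not a constant, and the term $\ind(p)^2$ measures its variation exactly.

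The proofs of the counts use polynomial parametrizations with base points allowed, a device familiar from Givental's work \cite{Givental}. We compare the ellipses with the hyperbolas through $p$. They solve two real forms of one system of equations, and the whole count is carried by the trivial solution of this system. The proof of Theorem \ref{main-1}(1) is independent and uses a maximum principle.

\section{Preliminaries}

\subsection{Local degrees and local forms}\label{local}
Let $g=(g_1,\dots,g_m)$ be polynomials in $m$ variables over a field $k$, with an isolated zero at the origin. Let $Q$ be the local algebra of this zero and $J$ the Jacobian determinant of $g$. Choose a linear function $\rho:Q\to k$ with $\rho(J)=\dim Q$. The bilinear form $(a,a')\mapsto\rho(aa')$ is non-degenerate, and its isometry class does not depend on $\rho$. We call it the \emph{local form} of $g$. Over $\R$ its signature is the local topological degree of $g$, see \cite{EL}, \cite{KW}.

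We write $W(k)$ for the Witt ring of $k$.

\begin{lemma}\label{leading}
Assume that the lowest homogeneous parts $g_i^0$ of the $g_i$ have no common non-trivial zero over $\bar k$. Then the local forms of $g$ and $g^0$ have the same rank and the same class in $W(k)$. This class is $0$ if $\sigma=\sum(\deg g^0_i-1)$ is odd.
\end{lemma}

\begin{proof}
The $g_i^0$ form a regular sequence. Hence the graded algebra associated with the powers of the maximal ideal $\m\subset Q$ is the algebra $Q^0$ of $g^0$. The Hilbert function of $Q^0$ is symmetric and its top degree is $\sigma$. The identification $\m^\sigma=Q^0_\sigma$ takes the Jacobian of $g$ to that of $g^0$.

Put $l=\lfloor\sigma/2\rfloor$. The ideal $I=\m^{l+1}$ is isotropic, and $I^\perp=\m^{\sigma-l}$ by comparison of dimensions. So the local form is Witt equivalent to the form induced on $I^\perp/I$. This space is $0$ if $\sigma$ is odd. If $\sigma$ is even, it is $Q^0_l$ with the form given by multiplication into $Q^0_\sigma$, which depends only on $g^0$.
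\end{proof}

If $d=n$ and no line of $X$ over $\bar k$ passes through $p\in X(k)$, we denote by $\omega_p$ the local form of the Taylor map $f$. Its rank is $\mu$, and over $\R$ its signature is $\ind(p)$. The ideal $(f_{ji})$ is generated by the coefficients, with respect to $x_0$, of all the elements of $(F_1,\dots,F_r)$. It is therefore unaffected by a change of the generators $F_j$ and by a substitution $x_0\mapsto x_0+\ell(x)$. Thus $\omega_p$ is well defined up to a scalar factor. Lemma \ref{leading} shows that
\begin{equation}\label{odd}
\omega_p=0\ \text{ in } W(k)\qquad\text{if }\ \sum_j\binom{d_j}2\ \text{ is odd.}
\end{equation}

\subsection{Equations of conics}
For $\xi=(v,w,b)\in k^n\times k^n\times k$ we put
\begin{equation}\label{Psi}
\Psi_j(\xi)=F_j(t^2+b,\ tv+w)=\sum_{i=1}^{d_j}f_{ji}(tv+w)\,(t^2+b)^{d_j-i}.
\end{equation}
This is a polynomial in $t$ of degree less than $2d_j$. Its coefficients, taken in the order of increasing powers of $t$ for $j=1,\dots,r$, define a polynomial map $\Psi:k^{2n+1}\to k^{2d}$. The variables are ordered as $w_1,v_1,\dots,w_n,v_n,b$. We write $\Psi^b$ for the map obtained by fixing $b$.

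The group $\G_m$ acts by $\lambda\cdot\xi=(\lambda v,\lambda^2w,\lambda^2b)$, and the coefficients of $\Psi_j$ are homogeneous of weights $2d_j,\dots,2,1$. We denote by $e=(v,2w,2b)$ the generating vector field. The zeros of $\Psi$ with $v=w=0$ will be called \emph{trivial}.

\begin{lemma}\label{zeros}
Assume that no line of $X$ over $\bar k$ passes through $p$. Then, over any extension $L$ of $k$, the formula $t\mapsto[t^2+b:tv+w]$ gives a bijection between the $L^*$-orbits of non-trivial zeros of $\Psi$ and the conics of $X$ through $p$ defined over $L$. A conic is tangent to the hyperplane $x_0=0$ if and only if $b=0$.
\end{lemma}

\begin{proof}
If $v,w$ are linearly dependent and not both zero, the formula defines a non-constant map to a line through $p$. For a zero of $\Psi$ this line would lie in $X$, which is excluded. If $v,w$ are independent, the formula parametrizes a conic and sends $t=\infty$ to $p$.

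Conversely, a conic through $p$ has a parametrization over $L$ sending $\infty$ to $p$, unique up to an affine change of $t$. Its component $x_0$ has degree exactly $2$, and the other components have degree at most $1$. Making $x_0$ monic and completing the square leaves only the freedom of rescaling $t$. The last claim is clear.
\end{proof}

Over $\R$, the conics with $b>0$, $b<0$ and $b=0$ are respectively the ellipses, the hyperbolas and the parabolas of the chart $x_0=1$.

\begin{lemma}\label{general}
On a non-singular complete intersection of index one, the general points contain a dense Zariski open set. If $p$ is general, then at each non-trivial zero of $\Psi$ the differential $d\Psi$ is surjective, with kernel spanned by $e$.
\end{lemma}

\begin{proof}
For $p$ outside a proper closed subset, all the rational curves of degree at most $2$ through $p$ are free \cite[II.3.11]{K-book}. Here $-K_X$ is the hyperplane class, and a free curve has anticanonical degree at least $2$. So there are no lines through $p$. The normal bundle $N$ of a conic through $p$ is nef of degree $0$, hence trivial.

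The quotient of $\{v\wedge w\ne0\}$ by the free action of $\G_m$ is the variety of conics of $\PP^n$ through $p$, and the equations $\Psi=0$ define in it the scheme of conics contained in $X$. Thus $\ker d\Psi/\la e\ra$ is the tangent space $H^0(N(-p))$ of that scheme. This space is zero when $N$ is trivial, and surjectivity follows by counting dimensions.
\end{proof}

\subsection{Two kinds of conics}\label{kinds}
Let $d=n$, let $p$ be general, and let $C$ be a conic through $p$ given by a zero $\xi$ over a field $L$. Choose a linear form $\eta$ with $\eta(e)\ne0$ at $\xi$, and put
$$
\Delta(C)=-2\,\frac{\det(d\Psi,\eta)}{\eta(e)}\in L^*/L^{*2}.
$$
The ratio does not depend on $\eta$, since numerator and denominator are linear in $\eta$ and vanish simultaneously. If $b\ne0$, we can take $\eta=db$ and get
\begin{equation}\label{J}
\Delta(C)=-J(\xi)/b,
\end{equation}
where $J$ is the Jacobian determinant of $\Psi^b$. Note that $J$ has even weight, namely $\sum d_j(2d_j+1)-3n=2\sum d_j^2-2n$.

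For a real conic we define $s(C)$ to be the sign of $\Delta(C)$.

\begin{lemma}\label{intrinsic}
The class $\Delta(C)$ does not depend on the choice of $\xi$, of the equations $F_j$, or of the coordinates.
\end{lemma}

\begin{proof}
Replacing $\xi$ by $\lambda\cdot\xi$ multiplies the ratio by $\lambda^{2\sum d_j^2-2n-2}$, which is a square.

Two systems of equations differ by a matrix of forms which is block triangular with respect to the degrees, with constant invertible diagonal blocks. The induced transformation of the target of $\Psi$ is block triangular too. Its determinant is a square, since each $\Psi_j$ has an even number of coefficients.

A linear change of $x$ acts on both $v$ and $w$, and so has a square determinant. A rescaling of $x_0$ reduces to a linear change of $x$ and a rescaling of the $F_j$.

Finally, the substitution $x_0\mapsto x_0+\ell(x)$ replaces $\Psi(\xi)(t)$ by $\Psi(\xi')(t+a)$, where
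$$
a=\ell(v)/2,\qquad \xi'=(v,\ w-av,\ b+\ell(w)-a^2).
$$
The map $\xi\mapsto\xi'$ commutes with $\G_m$ and has Jacobian $1$. The shift of $t$ has determinant $1$, and its dependence on $\xi$ does not affect the differential at a zero of $\Psi$.
\end{proof}

\subsection{The trivial solution}\label{trivial}
Put $\beta=t^2+b$ and expand $\Psi_j$ in powers of $\beta$:
$$
\Psi_j=\sum_{i=1}^{d_j}\psi_{ji}\,\beta^{d_j-i},\qquad \deg_t\psi_{ji}\le1.
$$
The basis $1,t,\beta,t\beta,\dots$ is unitriangular with respect to the monomial basis, and a permutation of pairs of coordinates is even. So the passage from $\Psi^b$ to $(\psi_{ji})$ has determinant $1$. The summand of \eqref{Psi} with index $i'$ contributes only to the $\psi_{ji}$ with $i\le i'$. Hence
\begin{equation}\label{digits}
\psi_{ji}=\bigl(f_{ji}(tv+w)\bmod\beta\bigr)+(\text{terms of degree}>i\text{ in }v,w).
\end{equation}
In other words, the lowest part of $(\psi_{ji})$ is the Taylor map itself, evaluated on the algebra $E=k[t]/(t^2+b)$:
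$$
f_E:E^n\to E^d .
$$
Here $E$ is identified with $k^2$ by the basis $1,t$, both in the source and in the target.

If $d=n$ and $-b=\tau^2\ne0$, then evaluation at $t=\pm\tau$ turns $f_E$ into $f\times f$, by one and the same linear substitution in the source and in the target. In particular, if there are no lines through $p$ and $b\ne0$, then Lemma \ref{leading} applies to $(\psi_{ji})$.

\section{Proof of main theorems}

\subsection{Ellipses and hyperbolas}

\begin{proposition}\label{degrees}
Let $X$ be defined by real forms with $d=n$, and let $p\in X_\R$. Assume that $X$ contains no complex line and no real parabola through $p$. Then:
\begin{enumerate}
\item the maps $\Psi^{1},\Psi^{-1}:\R^{2n}\to\R^{2n}$ are proper and have the same degree;
\item the origin is an isolated zero of both maps, with local degree $\mu$ for $\Psi^1$ and $\ind(p)^2$ for $\Psi^{-1}$.
\end{enumerate}
\end{proposition}

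\begin{proof}
We claim that $\Psi^b$, $-1\le b\le1$, is a proper homotopy. Otherwise, $\Psi$ is bounded on a sequence with $|b|\le 1$ along which $R=(|v|^4+|w|^2)^{1/4}$ tends to infinity. Act on this sequence by $\lambda=1/R$ and pass to a convergent subsequence. Since all the components of $\Psi$ have positive weight, the limit is a non-trivial real zero with $b=0$. By Lemma \ref{zeros} it gives a real parabola. This proves (1).

By Subsection \ref{trivial} and Lemma \ref{leading}, the local degree of $\Psi^b$, $b=\pm1$, is that of $f_E$. For $b=1$ we have $E=\C$, and $f_E$ is the holomorphic map $f:\C^n\to\C^n$, with the complex orientation on both sides. Its degree is $\prod_{j,i} i=\mu$. For $b=-1$, the map $f_E$ is linearly conjugate to $f\times f$ acting on $\R^n\times\R^n$. Its degree is $\ind(p)^2$.
\end{proof}

\subsection{Proof of Theorem \ref{main-2}}
By Lemma \ref{intrinsic}, we may choose the hyperplane $x_0=0$ so that it is tangent to none of the finitely many conics through $p$. Each real ellipse through $p$ gives two zeros $(\pm v,w)$ of $\Psi^1$, and each real hyperbola gives two zeros of $\Psi^{-1}$. By \eqref{J} these zeros are simple, with local degree $-s(C)$ for an ellipse and $s(C)$ for a hyperbola. There are no other non-trivial real zeros. So Proposition \ref{degrees} gives
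$$
\mu-2\sum_{\text{ellipses}}s(C)=\ind(p)^2+2\sum_{\text{hyperbolas}}s(C),
$$
which is \eqref{count}.\qed

\subsection{Proof of Theorem \ref{main-1}(2)}
If a complex line of $X$ passes through $p$, then either it is real or it forms a conjugate pair with another such line. This covers the case $d<n$, in which the $d$ forms $f_{ji}$ have a common zero in $\PP^{n-1}$.

Let $d=n$, and suppose that $p$ lies neither on a complex line nor on a real conic of $X$. By Lemma \ref{zeros}, the origin is then the only real zero of $\Psi^1$ and of $\Psi^{-1}$. Proposition \ref{degrees} gives $\mu=\ind(p)^2$, contrary to the assumption.

For a hypersurface of degree $n\ge2$ we have $\mu=n!$. By Bertrand's postulate some prime divides $n!$ exactly once, so $\mu$ is not a square.\qed

\subsection{Conics without real points}
Let $B_m$ be the space of complex binary forms of degree $m$ in $y_0,y_1$. Denote by $*$ the antilinear ring automorphism of $\C[y_0,y_1]$ with $y_0^*=-y_1$ and $y_1^*=y_0$. Its square acts on $B_m$ as $(-1)^m$. Let $V_m\subset B_{2m}$ be the real subspace fixed by $*$. The space $V_1$ has the basis
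$$
y_0^2+y_1^2,\qquad i(y_0^2-y_1^2),\qquad 2iy_0y_1,
$$
and these three forms parametrize the conic $\Gamma=\{z_0^2+z_1^2+z_2^2=0\}$. Thus an element $A\in V_1^{n+1}$ is the same as a real linear map $\R^3\to\R^{n+1}$. The form $F_j(A)\in V_{d_j}$ is the restriction of $F_j\circ A$ to $\Gamma$.

We regard $A\mapsto F_j(A)$ as a polynomial map of real vector spaces $V_1^{n+1}\to V_{d_j}$.

\begin{lemma}\label{frame}
If $d\le n$, then for every $A\in V_1^{n+1}$ there are $U_1,\dots,U_4\in V_1^{n+1}$, not all zero, such that the differentials at $A$ satisfy
$$
dF_j(U_l)=0\quad\text{for all }j,l,\qquad\quad \sum_{l=1}^4d^2F_j(U_l,U_l)=0\quad\text{for all }j.
$$
\end{lemma}

\begin{proof}
Consider the complex linear map
$$
B_1^{n+1}\to\bigoplus_jB_{2d_j-1},\qquad P\mapsto\Bigl(\sum_{a=0}^n\frac{\partial F_j}{\partial x_a}(A)\,P_a\Bigr)_j .
$$
The source has dimension $2n+2$ and the target has dimension $2d$, so the kernel contains some $P\ne0$. It also contains $P^*$, because the coefficients $\frac{\partial F_j}{\partial x_a}(A)$ are fixed by $*$. Put
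$$
U_l=\sigma_lP+\sigma_l^*P^*,\qquad(\sigma_1,\dots,\sigma_4)=(y_0,\ iy_0,\ y_1,\ iy_1).
$$
These vectors are fixed by $*$ and satisfy $dF_j(U_l)=0$. They are not all zero, since $U_1-iU_2=2y_0P$. Furthermore,
$$
\sum_l\sigma_l^2=\sum_l(\sigma_l^*)^2=0,\qquad \sum_l\sigma_l\sigma_l^*=-2y_0y_1+2y_1y_0=0.
$$
Hence the components of the $U_l$ satisfy $\sum_lU_{l,a}U_{l,a'}=0$ for all $a,a'$. It remains to note that
\[
d^2F_j(U,U)=\sum_{a,a'}\frac{\partial^2F_j}{\partial x_a\partial x_{a'}}(A)\,U_aU_{a'}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main-1}(1)}
We show first that the equations $F_j(A)=0$ have a solution $A\ne0$ in $V_1^{n+1}$. Suppose that they do not. Fix Euclidean norms on $V_1^{n+1}$ and on the $V_{d_j}$, and put
$$
\Phi(A)=\sum_j|F_j(A)|^2.
$$
Then $\Phi$ is positive on the unit sphere, and $\Phi(cA)\ge c^2\Phi(A)$ for $c\ge1$. So the set $\{\Phi\le1\}$ is a compact neighborhood of the origin. Let $A$ be a point of this set farthest from the origin. We have $\Phi(A)=1$ and
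$$
d\Phi(A)=2\sum_jd_j|F_j(A)|^2>0,
$$
where the differential is taken at $A$. Hence the hypersurface $\Phi=1$ is smooth at $A$, and the gradient of $\Phi$ at $A$ is $2\nu A$ with $\nu>0$. The second order condition for a constrained maximum of $|A|^2$ reads
$$
d^2\Phi(U,U)\ge2\nu|U|^2\qquad\text{whenever }d\Phi(U)=0.
$$
This applies to the vectors $U_l$ of Lemma \ref{frame} and gives $\sum_l d^2\Phi(U_l,U_l)>0$. On the other hand, by the same lemma,
$$
\sum_ld^2\Phi(U_l,U_l)=2\sum_{j,l}|dF_j(U_l)|^2+2\sum_j\Bigl\la F_j(A),\sum_ld^2F_j(U_l,U_l)\Bigr\ra=0,
$$
a contradiction.

Now view a solution $A\ne0$ as a linear map $\R^3\to\R^{n+1}$. If its rank is $1$, it sends $\Gamma$ to a real point of $X$. If its rank is $2$, it sends $\Gamma$ onto a real line of $X$. Both are impossible when $X_\R=\varnothing$. So the rank is $3$, and $A(\Gamma)\subset X$ is a real conic.\qed

\subsection{Proof of Theorem \ref{main-3}}
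For the lower bound it suffices, by Theorem \ref{main-2}, to check that $\ind(p)=0$. If $n\equiv2,3\bmod4$, this follows from \eqref{odd}.

Assume that the component $S\subset X_\R$ containing $p$ lies in an affine chart. Then $S$ meets no real line of $X$. So the Taylor maps at the points of $S$, taken in this chart, form a continuous family of proper maps, and $\ind$ is constant on $S$. At a point of $S$ farthest from the origin of the chart, the quadratic part $f_2$ is definite on the kernel of the linear part $f_1$. Thus $(f_1,f_2)$ omits one of the values $(0,\pm1)$, so that $f$ is not surjective and has degree $0$.

For sharpness, consider the affine equation
$$
-2x_n+q(x)+\sum_{i=3}^n\delta^{i-2}g_i(x)=0,\qquad q(x)=x_1^2+\dots+x_n^2,
$$
with $p=0$ and small $\delta>0$. Here the $g_i$ are real forms of degree $i$, chosen so that $q=g_3=\dots=g_n=0$ defines $n!$ simple points of $\PP^{n-1}$, none of them on $x_n=0$. The component of the real locus through $p$ is close to a unit sphere and lies in the ball $|x|\le3$. Every real conic through $p$ has its real locus in this component. So it is an ellipse $x=(tv+w)/(t^2+1)$, and the values at $t=0,1$ give $|w|\le3$ and $|v+w|\le6$.

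We use the equations $\psi_i=0$ of Subsection \ref{trivial} with $b=1$, and identify the pair $(v,w)$ with $z=w+\sqrt{-1}\,v\in\C^n$. After dividing $\psi_i$ by $\delta^{i-2}$ for $i\ge2$, the system is still polynomial in $\delta$. Its lowest part does not depend on $\delta$ and vanishes only at $0$. Hence some neighborhood of the origin, independent of small $\delta$, contains no other zero. At $\delta=0$ the system becomes
$$
-2z_n+|v|^2=0,\qquad q(z)=g_3(z)=\dots=g_n(z)=0,
$$
where $|v|^2$ appears as the quotient of $q(tv+w)$ by $t^2+1$.

Away from the origin, the last $n-1$ equations cut out transversally $n!$ complex lines $z=\lambda\zeta$. On each of them $|v|^2=|z|^2/2$, and for $\lambda\ne0$ the first equation reduces to $\bar\lambda=4\zeta_n/|\zeta|^2$. So there are exactly $n!$ non-trivial zeros, all simple. Since the zeros are uniformly bounded, the same is true for small $\delta>0$, and we get exactly $n!/2$ real conics through $p$.

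For the same reasons, this number is unchanged by a small perturbation of the equation that keeps $p$ on the hypersurface. Such a perturbation makes $X$ non-singular and $p$ general.\qed

\section{From signs to quadratic forms}\label{forms}

\subsection{A count over an arbitrary field}
For a form $\omega=\la a_1,\dots,a_m\ra$, its second exterior power is $\Lambda^2\omega=\sum_{i<j}\la a_ia_j\ra$. It does not change when $\omega$ is multiplied by a scalar. For a finite extension $L/k$ and $a\in L^*$, we denote by $\Tr_{L/k}\la a\ra$ the form $(x,y)\mapsto\Tr_{L/k}(axy)$ on $L$.

\begin{theorem}\label{arithmetic}
Let $X$ be a non-singular complete intersection of index one over a field $k$, and let $p\in X(k)$ be general. Then
$$
\sum_{C\ni p}\Tr_{k(C)/k}\la\Delta(C)\ra=-\Lambda^2\omega_p\qquad\text{in }W(k),
$$
where $C$ runs over the closed points of the scheme of conics of $X$ through $p$, and $k(C)$ is the residue field of $C$. The form on the left has rank
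$$
N=2^{-n-1}\prod_j(2d_j)!-\mu^2/2 .
$$
\end{theorem}

We use the following results of Scheja and Storch \cite{SS} (see also \cite{KW}). Let $g_1,\dots,g_m$ be polynomials in $m$ variables over a noetherian ring, whose quotient algebra is finite and free over that ring. Then this algebra carries a unimodular symmetric bilinear form which commutes with base change. Over a field $K$, the form is an orthogonal sum over the zeros of $g$. A zero at the origin contributes the local form of Subsection \ref{local}. A simple zero with residue field $M$ contributes $\Tr_{M/K}\la J\ra$, where $J$ is the Jacobian.

\begin{proof}[Proof of Theorem \ref{arithmetic}]
Choose the hyperplane $x_0=0$ tangent to none of the conics through $p$. Then $b$ and the components of $\Psi$ form a homogeneous system of parameters of $k[v,w,b]$. Hence $k[v,w,b]/(\Psi)$ is a free $k[b]$-module. By the weighted B\'ezout theorem its rank is $2^{-n}\prod(2d_j)!$.

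Put $K=k(b)$. Let $\partial:W(K)\to W(k)$ be the second residue homomorphism at $b=0$, so that $\partial\la u\ra=0$ and $\partial\la bu\ra=\la u(0)\ra$ if $u$ is a unit at $0$. The Scheja--Storch form of $\Psi^b$ over $K$ comes from a unimodular form over $k[b]$, so its residue is zero. We compute this residue as a sum over the zeros of $\Psi^b$.

Let $C$ be a conic with $k(C)=L$, given by a zero $\xi=(v,w,c)$ over $L$. The orbit of $\xi$ defines a simple zero $\lambda\cdot\xi$ of $\Psi^b$, with residue field $M=L(b)[\lambda]/(c\lambda^2-b)$. As $J$ has even weight, $J(\lambda\cdot\xi)$ equals $J(\xi)$ up to a square. In the basis $1,\lambda$ we find
$$
\Tr_{M/L(b)}\la J(\xi)\ra=\la2J(\xi),\ 2J(\xi)\,b/c\ra .
$$
By \eqref{J}, the contribution of $C$ to the residue is therefore $\la-2\ra\Tr_{L/k}\la\Delta(C)\ra$.

At the origin, Subsection \ref{trivial} and Lemma \ref{leading} allow us to replace $\Psi^b$ by $f_E$, where $E=K(\tau)$, $\tau^2=-b$. Let $R$ be the local algebra of $f$ over $k$, and let $e_1,\dots,e_\mu$ be a basis of $R$ in which $\omega_p=\la a_1,\dots,a_\mu\ra$. Over $E$, the map $f_E$ is conjugate to $f\times f$ in the variables $w\pm\tau v$. So its local algebra becomes $R\otimes R\otimes E$, with the form $\omega_p\otimes\omega_p$. The Galois involution of $E/K$ interchanges the two factors $R$. The local algebra over $K$ is the fixed part, which has the orthogonal basis
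$$
e_i\otimes e_i,\qquad e_i\otimes e_j+e_j\otimes e_i,\qquad\tau(e_i\otimes e_j-e_j\otimes e_i)\qquad(i<j).
$$
The squares of these vectors are $a_i^2$, $2a_ia_j$ and $-2b\,a_ia_j$. Thus the origin contributes $\la-2\ra\Lambda^2\omega_p$ to the residue.

Adding up the contributions and cancelling $\la-2\ra$, we obtain the formula. Comparison of ranks gives $\mu^2+2N=2^{-n}\prod(2d_j)!$.
\end{proof}

Over $\R$ the signature of $\Lambda^2\omega_p$ is $\frac12(\ind(p)^2-\mu)$, so we recover Theorem \ref{main-2}.

\begin{cor}
If $\sum_j\binom{d_j}2$ is odd, then the form counting the conics through a general point is isometric to
$$
\frac{2N+\mu}4\,\la1\ra+\frac{2N-\mu}4\,\la-1\ra .
$$
In particular, it depends neither on $X$ nor on $p$.
\end{cor}

\begin{proof}
By \eqref{odd}, $\omega_p=m\la1\ra+m\la-1\ra$ with $m=\mu/2$. Hence $\Lambda^2\omega_p=m(m-1)\la1\ra+m^2\la-1\ra$, and the count is $m\la1\ra$ in $W(k)$. A form is determined by its Witt class and its rank.
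\end{proof}

\subsection{Low dimensions}
Table \ref{table} lists the outcome for surfaces, for threefolds, and for the quintic fourfold. Since $\ind(p)$ is the signature of a form of rank $\mu$, it is even in all these cases. The last row is the minimum of $\frac12|\mu-m^2|$ over the even integers $m$, or $\mu/2$ when \eqref{odd} applies.

\begin{table}[h]
\caption{Conics through a general real point}\label{table}
\begin{tabular}{c||cccccc}
$(d_1,\dots,d_r)$&$(3)$&$(2,2)$&$(4)$&$(2,3)$&$(2,2,2)$&$(5)$\\
\hline\hline
$\mu$&6&4&24&12&8&120\\
complex conics&27&10&972&198&76&49500\\
real conics, at least&3&0&4&2&4&10
\end{tabular}
\end{table}

\section{Further remarks}

\subsection{Real closed fields}
For fixed $n$ and $d_j$, each part of Theorem \ref{main-1} is a first order statement about the coefficients of the $F_j$. By the Tarski--Seidenberg principle it holds over every real closed field. In particular, we get the following answer to the uniformity question raised in \cite{BW} for quartic threefolds.

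\begin{cor}\label{closed}
Over any real closed field, every Fano complete intersection without rational points contains a non-singular geometrically irreducible curve of genus $0$ and degree $2$.\qed
\end{cor}

The degree cannot be lowered, since a real line has real points. Neither can the hypothesis $d\le n$ in Theorem \ref{main-1} be replaced by $d\le n+1$. Indeed, by the Noether--Lefschetz theorem a very general real quartic surface, with or without real points, contains no line and no conic.

\subsection{Higher index}
At a generic point, the pair of conjugate lines in Theorem \ref{main-1}(2) can be smoothed.

\begin{proposition}
Let $X$ be a non-singular real complete intersection with $d<n$. Then every real point outside a proper Zariski closed subset of $X$ lies on a real line or on a real conic of $X$.
\end{proposition}

\begin{proof}
We may assume that all the lines through $p$ are free \cite[II.3.11]{K-book}. Their scheme $\{f=0\}\subset\PP^{n-1}$ is then non-empty and smooth of dimension $n-1-d$. So $f:\C^n\to\C^d$ is a submersion at each of its non-trivial zeros $\zeta$. If the line with direction $\zeta$ is not real, then the real and imaginary parts of $\zeta$ are independent.

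Take $b=1$. By \eqref{digits}, the system $\e^{-i}\psi_{ji}(\e v,\e w)=0$ tends to $f(w+\sqrt{-1}\,v)=0$ as $\e\to0$. By the implicit function theorem it has, for small $\e\ne0$, a real solution with $w+\sqrt{-1}\,v$ close to $\zeta$. Then $v,w$ are independent, and $(\e v,\e w,1)$ defines a real conic of $X$ through $p$.
\end{proof}

\subsection{The correction term}
On a fixed complete intersection of index one, $\ind(p)^2$ is locally constant on the complement of the real lines in $X_\R$. It does take non-zero values, since the Taylor components of a hypersurface can be prescribed at will. For example, with $\zeta=x_1+\sqrt{-1}\,x_2$, the map
$$
f=\bigl(x_4,\ \operatorname{Re}\zeta^2,\ x_3^3,\ |x|^2\operatorname{Im}\zeta^2\bigr)
$$
is proper on $\R^4$ and has degree $\pm2$. A generic small perturbation of $f$ defines a quartic threefold with a general point at which the sum \eqref{count} is $10$. On a component lying in an affine chart the sum is $12$.

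If $d=n$ and $\mu$ is a perfect square, as for intersections of two cubics in $\PP^6$, then \eqref{count} gives a real conic through $p$ only when $\ind(p)^2\ne\mu$. We do not know whether Theorem \ref{main-1}(2) remains true in general at the points where $\ind(p)^2=\mu$.

\end{document}
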